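\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\sB}{\mathsf B}
\newcommand{\sD}{\mathsf D}
\newcommand{\sE}{\mathsf E}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\unif}{\mathbf u}

\allowdisplaybreaks
\title{Consensus in 3-Majority with many labels on expander graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

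\begin{abstract}
A decentralized process that starts from a tie must create an advantage out of its own randomness before it can reach agreement. A basic example is 3-Majority, in which every vertex repeatedly adopts the majority label of three random neighbors. Its consensus time on the complete graph is known up to logarithmic factors. On expanders, previous results require either a large initial advantage, or two labels and a second eigenvalue of order at most $n^{-1/4}$.

We show that, on every nearly regular $n$-vertex graph whose nontrivial eigenvalues are bounded by a small absolute constant, 3-Majority reaches consensus from \emph{any} configuration with $k$ labels in expected time $O(\min\{k\log n,\sqrt{n\log n}\})$. This covers expanders of bounded degree and answers, for 3-Majority, a question of Shimizu and Shiraga. For $k\le n^{1/5}$, the bound is optimal on every such graph.

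The proof explores the history of a vertex in stages, each time leaving part of that history unrevealed. This shows that the local correlations, although they can be much larger than the drift, affect two competing labels in almost exactly the same way. A gap created by random fluctuations is therefore amplified at the same rate as on the complete graph.
\end{abstract}

\section{Introduction and main contributions}

Sampling dynamics are among the simplest protocols for reaching agreement in a network. Each vertex stores a label, looks at a few random neighbors, and updates its label by a fixed rule. They need no identifiers and no additional memory, and they are studied both as distributed algorithms and as models of opinion formation~\cite{BCN20}.

This paper concerns \emph{3-Majority}. In each round, every vertex independently samples three neighbors uniformly with replacement. It adopts the label of the first sample if the first two labels agree, and the label of the third sample otherwise. This has the same law as taking the majority with uniform tie-breaking. We write $X_t$ for the configuration after $t$ rounds. The \emph{consensus time} is the first $t$ at which $X_t$ uses a single label.

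Our host graphs are expanders. We call a graph a \emph{$\lambda$-expander} if its maximum degree is at most twice its minimum degree, and all but one of the eigenvalues of its simple random walk lie in $[-\lambda,\lambda]$. Shimizu and Shiraga~\cite{SS25} determined the consensus time on the complete graph up to logarithmic factors, for any number $k$ of labels. They left open the behavior on expanders with $k\ge3$ labels and an arbitrary initial configuration. Even for $k=2$, logarithmic time from an arbitrary configuration was known only for $\lambda=O(n^{-1/4})$~\cite{SS20}, which forces the degrees to be $\Omega(\sqrt n)$.

The difficulty is one of scale. On the complete graph with $k$ nearly tied labels, the gap between two densities starts at about $n^{-1/2}$ and grows by a factor of about $1+1/k$ per round. On a $d$-regular graph, two samples have a common recent ancestor with probability at least $1/d$. For bounded $d$, the resulting correlations are of constant order, and a one-round estimate cannot distinguish the drift from the error. We show that these correlations nevertheless do not slow the process down.

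\begin{theorem}\label{thm:main}
There are absolute constants $\lambda>0$ and $K_0$ such that, on every $n$-vertex $\lambda$-expander and from every configuration with at most $k$ labels, the expected consensus time of 3-Majority is at most
\[
K_0\min\big\{k\log n,\ \sqrt{n\log n}\big\}.
\]
\end{theorem}

We comment on the statement. First, the hypothesis holds asymptotically almost surely (a.a.s.) for random $d$-regular graphs with $d$ a large constant~\cite{Fri08}, and for $G(n,p)$ when $np/\log n$ exceeds a large constant~\cite{CO07}. Second, by the Markov property, the consensus time exceeds $2m$ times the stated bound with probability at most $2^{-m}$, for every integer $m\ge1$. Third, an arbitrary constant $\lambda<1$ would not do, since consensus can take exponential time on stochastic block models with a constant spectral gap~\cite{SS19}.

When $k$ is not too large, the bound is sharp on every graph to which it applies.

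\begin{proposition}\label{prop:lower}
Let $\lambda$ be as in Theorem~\ref{thm:main} and let $2\le k\le n^{1/5}$. On every $n$-vertex $\lambda$-expander, if the initial labels are independent and uniform in $\{1,\ldots,k\}$, then a.a.s.\ the consensus time exceeds $(k\log n)/30$.
\end{proposition}

Our argument has parallels with the analysis of label propagation on $G(n,p)$ by Kiwi, Lichev, Mitsche and Pra\l{}at~\cite{KLMP}. They reveal the randomness in stages, compare two labels conditionally on all other competitors, and then amplify a gap produced by fluctuations. Their exploration concerns the edges of a random graph over a bounded number of rounds. Here the graph is fixed and the process may run for polynomially many rounds, and we explore the samples, backwards in time.

\subsection{Outline of the proof}

The current densities of the labels are a poor state variable, because their drift depends on how the labels are arranged. We follow instead the \emph{forecast} $\Phi_t$: the expected densities $L$ rounds later, where $L$ is a small multiple of $\log n$. We show that the drift of the forecast is close to the drift on the complete graph, with an error \emph{proportional to the gap} between the labels being compared. We also bound its fluctuations from both sides.

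The rest of the proof proceeds in epochs. If $k$ labels remain, then within $O(k\log n)$ rounds the gaps between them grow until $|\Phi_t|^2$ exceeds $1/k$ by a constant factor. Within another $O(k\log n)$ rounds, a constant fraction of the labels disappears. An initial epoch, driven by fluctuations alone, reduces the number of labels to $O(\sqrt{n/\log n})$.

\subsection{Technical tools}

The main tool is Lemma~\ref{lem:key}, which compares the evolution of two initial laws. To prove it, we reveal the history of a vertex except behind one \emph{gate}, a site through which all the influence of its own history must pass. The unrevealed part is fresh, apart from having to avoid the revealed part. We remove this constraint by subtracting the event that it fails, and on that event we explore again. This use of inclusion--exclusion comes from the lace expansion~\cite{BS85,HS90}, with gates in the role of pivotal bonds. Histories of this kind are the standard dual for voter model perturbations~\cite{CDP13}.

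Differentiating Lemma~\ref{lem:key} controls the fluctuations of the forecast, but loses a factor $\sqrt k$ during the first rounds. We recover that factor by merging labels at random.

\subsection{Related work}

On the complete graph, 3-Majority with many labels was analyzed in~\cite{BCNPST17,BCNPT16,BCEKMN17,GL18}. Shimizu and Shiraga~\cite{SS25} proved that, with high probability, the consensus time is $O(k\log n)$ for $k=o(\sqrt n/\log n)$ and $O(\sqrt n\log^2n)$ in general. Recent work treats the dependence on the largest initial density~\cite{DAr26} and arbitrary sample sizes~\cite{DRSSV26}, still on the complete graph. We borrow the division into epochs from Ghaffari and Lengler~\cite{GL18}. The use of the squared norm of the densities, and the elimination of the labels below it, come from~\cite{SS25}. A single potential that captures both the creation and the amplification of gaps is also used in~\cite{DRSSV26}.

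On expanders, the related 2-Choices rule with two labels and an initial bias was studied in~\cite{CER14,CERRS15}. Cooper, Radzik, Rivera and Shiraga~\cite{CRRS17} allowed many labels on regular expanders, provided that the leading label is ahead by $\Omega(\lambda n)$ vertices. For two labels, Shimizu and Shiraga~\cite{SS20} require either a lead of $\Omega(\lambda^2n+\sqrt{n\log n})$ or $\lambda=O(n^{-1/4})$. On graphs of bounded degree, all these results need a lead linear in $n$.

\section{Preliminaries}

\paragraph{Notation.}
Let $P$ be the transition matrix of the simple random walk and $\pi$ its stationary law. Then $1/(2n)\le\pi(v)\le2/n$ and $P^j(v,v')\le2\lambda^j+2/n$. Labels are positive integers, and $[k]=\{1,\ldots,k\}$. For vectors indexed by labels, $|\cdot|$ is the Euclidean norm, $|\cdot|_1$ is the $\ell^1$-norm, and $e_a$ is a basis vector. For a scalar or vector function $f$ on the vertices, set $\|f\|^2=\sum_v\pi(v)|f(v)|^2$ and $\|f\|_1=\sum_v\pi(v)|f(v)|$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.

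A \emph{product law} $\nu=(\nu_v)$ gives the vertices independent labels from a finite set. A configuration $x$ is identified with the product law $(e_{x(v)})$. When $X_0\sim\nu$, let $q_t(v)$ be the law of $X_t(v)$, and put
\[
\phi_t=\phi_t(\nu)=\sum_v\pi(v)q_t(v),\qquad \gamma_t=|\phi_t|^2,\qquad \mu_t=\max_i\phi_t(i).
\]
Note that $\gamma_t\le\mu_t\le|\phi_t|$, and that $\phi_{t+1}\le3\phi_t$ coordinatewise. The update rule applied to three independent labels of law $p$ returns a label of law $T(p)$, where $T(p)_i=p_i(1+p_i-|p|^2)$. The Jacobian
\[
J(p)=(1-|p|^2)\,\mathrm{Id}+2(\operatorname{diag}p-pp^\top)
\]
is symmetric, with eigenvalues in $[1-|p|^2,\,1+2\max_ip_i]$. Given $X_0=x$, the configuration $X_1$ has the product law $T(Px)$.

The letters $C$ and $c$ denote positive absolute constants that may change between occurrences. They do not depend on the following five constants, which we fix in this order: $A$ large, $\beta$ small, an integer $C_0$ large, $\eta$ small, and $\lambda$ small. Constants in $O(\cdot)$ may depend on these five. Set
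\[
L=\Big\lceil\frac{10\log n}{\log(1/\eta)}\Big\rceil,\qquad H=(C_0+2)L,\qquad \Phi_t=\phi_L(X_t).
\]
We assume that $n$ is large, and we take $\eta$ so small that $C^H\le n^{1/1000}$ for each of the finitely many absolute constants $C$ below.

\paragraph{Probabilistic tools.}
The concentration and moment estimates that we need are in Appendix~\ref{ap:tools}. The following lemma carries the structural part of the argument. Primed quantities refer to $\nu'$.

\begin{lemma}[Comparison of two evolutions]\label{lem:key}
Let $\nu,\nu'$ be product laws and let $t<H$. Suppose that $\gamma_s,\gamma'_s\le0.95$ for all $s\le t$. Let $\Lambda$ be a set of labels containing the support of every $q_s(v)-q'_s(v)$. Put
\[
b(v)=|\nu_v-\nu'_v|_1,\qquad m_s=\gamma_s+\gamma'_s+\max_{i\in\Lambda}\big(\phi_s(i)+\phi'_s(i)\big).
\]
Then
\[
\big|\phi_{t+1}-\phi'_{t+1}-\big(T(\phi_t)-T(\phi'_t)\big)\big|
\le\eta\,m_t|\phi_t-\phi'_t|+\eta^{t+1}\|b\|+n^{-0.9}\|b\|_1.
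\]
\end{lemma}

The proof is in Appendix~\ref{ap:key}. Both factors in the first error term are needed. The factor $|\phi_t-\phi'_t|$ lets us detect very small gaps, and the factor $m_t$ keeps the error below a drift of order $1/k$.

\section{Technical overview of the amplification}

We describe here how Lemma~\ref{lem:key} leads to Theorem~\ref{thm:main}. Full statements and proofs are in Appendix~\ref{ap:main}.

\subsection{Drift and fluctuations of the forecast}

Apply Lemma~\ref{lem:key} to $X_t$ and to the configuration obtained by exchanging two labels $i$ and $j$. Up to a negligible error, the gap $\Phi_t(i)-\Phi_t(j)$ is multiplied in expectation by $1+\rho$, where
\[
\big|\rho-\big(\Phi_t(i)+\Phi_t(j)-|\Phi_t|^2\big)\big|\le\eta\big(\Phi_t(i)+\Phi_t(j)+2|\Phi_t|^2\big).
\]
This is Lemma~\ref{lem:drift}, which also shows that $|\Phi_t|$ has essentially nonnegative drift. Lemma~\ref{lem:noise} shows that one step has total variance $1/n$, up to a factor $M^2$. Near a tie between $k$ labels, half of the gaps receive their share of this variance, and $M=\exp(O(1+L/k))$.

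\subsection{The nearly balanced regime}

Near a tie, we average a smoothed logarithm of the gap over all pairs of labels. This potential is $O(\log n)$, and Lemma~\ref{lem:escape} shows that it gains $\Omega(1/k)$ per round. For $k\ge L$, the factor $M$ is bounded and a one-round computation suffices. For $k<L$, we use blocks of $C_0L$ rounds. Over such a block the amplification outweighs $M$, and a fourth moment bound gives anticoncentration.

\subsection{The unbalanced regime}

Once $|\Phi_t|^2\ge a$, with $a$ at least a large multiple of $\sqrt{(\log n)/n}$, this quantity is unlikely to fall much below $a$ during the next $O((\log n)/a)$ rounds. Labels with forecast noticeably below $a$ then decay. In expectation, only about $1/a$ labels ever come close to $a$, and all the others disappear (Lemma~\ref{lem:elim}). Taking $a$ slightly above $1/k$ completes an epoch.

\section{Concluding remarks}

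Our value of $\lambda$ is very small, and it would be interesting to find the best one. We also do not know whether $\sqrt{n\log n}$ is the correct order for large $k$.

The question in~\cite{SS25} was also asked for 2-Choices, which we do not treat. Under that rule a vertex consults its own label. Some branches of a history then do not move, and the estimate in Step~3 of Appendix~\ref{ap:key} fails.

\appendix

\section{Appendix}

\subsection{Probabilistic tools}\label{ap:tools}

We use three standard facts about a function $f$ of independent variables $(x_v)$; see~\cite{BLM13}.
\begin{itemize}
\item The Efron--Stein inequality states that $\operatorname{Var}f\le\frac12\sum_v\E(f-f^{(v)})^2$, where $f^{(v)}$ is obtained by resampling $x_v$.
\item By orthogonality, $\operatorname{Var}f\ge\sum_v\operatorname{Var}\E[f\mid x_v]$.
\item McDiarmid's inequality states that $\Prob(f\ge\E f+r)\le\exp(-2r^2/\sum_vc_v^2)$ if changing $x_v$ changes $f$ by at most $c_v$.
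\end{itemize}

A \emph{site} is a pair $(v,s)$ of a vertex and a time. Its \emph{history} is the directed graph on sites obtained by following the samples back to time $0$. The history of $(v',s)$ contains $(v,0)$ with probability at most $3^sP^s(v',v)$.

\begin{lemma}\label{lem:conc}
If $X_0$ has product law $\nu$ and $s\le H$, then $|\phi_s(X_0)-\phi_s(\nu)|\le n^{-0.48}$ with probability at least $1-n^{-20}$. Consequently, given $X_0$, with probability at least $1-n^{-19}$ we have $|\phi_s(X_r)-\phi_{r+s}(X_0)|\le n^{-0.47}$ whenever $r+s\le H$.
\end{lemma}

\begin{proof}
Changing one initial label moves $\phi_s$ by at most $3^{s+1}/n$. Hence $\E|\phi_s(X_0)-\phi_s(\nu)|^2\le9^{s+1}/n$ by Efron--Stein, and McDiarmid's inequality applied to $|\phi_s(X_0)-\phi_s(\nu)|$ gives the first assertion. The second follows by applying the first in each round.
\end{proof}

\begin{lemma}\label{lem:fourth}
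Let $X_0$ be deterministic, let $\ell+L\le H$, and put $W=\Phi_\ell(i)-\Phi_\ell(j)$. Then
\[
\E(W-\E W)^4\le3(\operatorname{Var}W)^2+n^{-2.9}.
\]
\end{lemma}

\begin{proof}
We must bound the fourth cumulant of $W$. Let $\omega$ be the samples of the first $\ell$ rounds. Let $\omega'$ consist of a vertex $v\sim\pi$ and the samples of the next $L$ rounds. Then $W=\E_{\omega'}F(\omega,\omega')$, where $|F|\le1$ and $F$ is determined by the history of $(v,\ell+L)$. By multilinearity, the fourth cumulant is the average, over independent $\omega'_1,\ldots,\omega'_4$, of the joint cumulant of the four functions $F(\cdot,\omega'_m)$.

Expand each of these functions in indicators of possible histories. The joint cumulant of four indicators vanishes unless the four histories have a connected intersection graph. Otherwise, its absolute value is at most $6\sum_{\mathcal P}\Prob_{\mathcal P}(\text{all four histories occur})$. Here $\mathcal P$ ranges over the partitions of $[4]$, and under $\Prob_{\mathcal P}$ different blocks use independent copies of $\omega$. The fourth cumulant is thus at most $6\sum_{\mathcal P}\Prob_{\mathcal P}(\text{the intersection graph is connected})$.

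Under each $\Prob_{\mathcal P}$, the histories can be generated from four independent ternary branching random walks started from $\pi$, by merging particles that must use the same samples. If the histories have a connected intersection graph, then so do the walks. Given three of the walks, the fourth meets them with probability at most $C^H/n$. Removing the leaves of a spanning tree one at a time gives the bound $C(C^H/n)^3\le n^{-2.9}$.
\end{proof}

\subsection{Staged exploration and proof of the comparison lemma}\label{ap:key}

We keep the notation of Lemma~\ref{lem:key}, and put
\[
\Delta_s=q_s-q'_s,\qquad \delta_s=\phi_s-\phi'_s,\qquad d_s=\|q_s-\phi_s\|+\|q'_s-\phi'_s\|.
\]
Coupling the initial labels optimally and using the same samples gives
\begin{equation}\label{eq:crude}
|\Delta_s(v)|\le3^s(P^sb)(v),\qquad |\delta_s|\le3^s\|b\|_1.
\end{equation}
Steps 1--4 prove the following claim, and Step 5 deduces the lemma from it. A vector is \emph{zero-sum} if its coordinates add up to zero.

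\begin{claim}\label{cl:exp}
Let $\zeta=C\lambda^{1/4}$ for a large absolute constant $C$. For $1\le t\le H$ and every zero-sum vector $\theta$ supported on $\Lambda$,
\begin{multline*}
\big\|\Delta_t-\big(T(Pq_{t-1})-T(Pq'_{t-1})\big)\big\|\\
\le\sum_{s<t}\zeta^{t-s}\big(\|\Delta_s-\theta\|+(m_s+d_s)|\theta|\big)+n^{-0.95}\big(|\theta|+\|P^tb\|\big).
\end{multline*}
\end{claim}

\paragraph{Step 1: Histories and gates.}
Fix a vertex $v$. Consider the tree of words of length at most $t$ over $\{1,2,3\}$, with root $\varnothing$. Put $Y_\varnothing=v$, and let each child of a word $w$ take an independent position with law $P(Y_w,\cdot)$. The site of $w$ is $(Y_w,t-|w|)$. Each leaf $w$ draws one label from $\nu_{Y_w}$ and one from $\nu'_{Y_w}$. The \emph{randomness below $w$} consists of the steps to the strict descendants of $w$ and the labels of the leaves extending $w$.

For a word $u$, build a directed graph $\cH(u)$ level by level, starting by keeping $u$. At the next level, examine the children of all kept words. Among those sharing a site, keep the lexicographically first, and redirect to it the arcs leading to the others. Then $\cH(u)$ is distributed as the history of the site of $u$. Running the update rule in $\cH(u)$ from the two families of leaf labels produces labels $\xi(u)$ and $\xi'(u)$ at $u$. Put $\Xi(u)=e_{\xi(u)}-e_{\xi'(u)}$. Averaging $\Xi(u)$ over the randomness below $u$ gives $\Delta_{t-|u|}(Y_u)$.

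For a strict descendant $w$ of $u$, define $\cH(u;w)$ in the same way, except that the children of $w$ are never examined. This graph does not depend on the randomness below $w$. Let $R(u;w)$ be the set of sites of its kept words other than $w$.

Let $F$ be a set of sites. A kept word $z\ne u$ of either graph is a \emph{gate} if it has no outgoing arcs, or if both of the following hold:
\begin{itemize}
\item every path from $u$ to a site reachable from $z$ passes through $z$;
\item no site reachable from $z$, including its own, lies in $F$.
\end{itemize}
The \emph{frontier} consists of the gates that are not reachable from another gate. Every maximal path from $u$ meets the frontier, so the labels on the frontier determine the label at $u$.

A kept word $w\ne u$ that is not a leaf is a gate of $\cH(u)$ exactly when $\cH(w)$ avoids $F\cup R(u;w)$. Indeed, $\cH(u)$ agrees with the union of $\cH(u;w)$ and $\cH(w)$ until the first level below $w$ at which these two share a site, and such a site violates the first condition. When $w$ is a gate, $\cH(u)$ is therefore obtained by gluing the two graphs at $w$. In that case the labels at $w$ are $\xi(w)$ and $\xi'(w)$, the graphs $\cH(u)$ and $\cH(u;w)$ have the same frontier, and one meets $F$ if and only if the other does.

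\paragraph{Step 2: The exploration.}
Let $\cB(u,F)$ be the event that $u$ is not a leaf and $\cH(u)$ meets $F$. Let $I(u,F,w)$ be the indicator that $\cH(u;w)$ meets $F$ and has $w$ in its frontier. At the root we take $F$ empty and omit the requirement of meeting $F$ from both definitions. By Step~1,
\[
\one_{\cB(u,F)}\one_{\{w\text{ is in the frontier of }\cH(u)\}}=I(u,F,w)\big(1-\one_{\cB(w,F\cup R(u;w))}\big).
\]
When $I(u,F,w)=1$, define a map $g_{u,F,w}$ on labels as follows. Give $w$ the label $a$. Give every other frontier gate $z$ of $\cH(u;w)$ the label $\xi'(z)$ if it precedes $w$ lexicographically, and $\xi(z)$ otherwise. Then $g_{u,F,w}(a)$ is the resulting label at $u$. A map $g$ on labels acts linearly on vectors by $ge_a=e_{g(a)}$. Switching the frontier from $\xi$ to $\xi'$ one gate at a time gives
\begin{equation}\label{eq:rec}
\one_{\cB(u,F)}\,\Xi(u)=\sum_wI(u,F,w)\,g_{u,F,w}\Big(\Xi(w)-\one_{\cB(w,F\cup R(u;w))}\,\Xi(w)\Big).
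\end{equation}

We iterate~\eqref{eq:rec} from the root; the iteration stops at the leaves. The result expresses $\Xi(\varnothing)$ as a sum of terms $\pm g\,\Xi(w)$. There is one term for each chain $\varnothing=w_0,w_1,\ldots,w_j=w$ of successive strict descendants, with $j\ge1$, whose $j$ indicators all equal one. Its sign is $(-1)^{j-1}$, and $g$ is the composition of its $j$ maps. We call $w$ the \emph{end} of the term. The other frontier gates met in its $j$ stages are its \emph{side gates}. No side gate extends another. Neither the indicators nor $g$ depend on the randomness below $w$. Hence, inside the expectation, we may replace $\Xi(w)$ by $\Delta_{t-|w|}(Y_w)$.

We add three more terms, each with sign $-1$. Their ends are the three children of the root, their side gates are the other two children, and their maps are defined as above by a single application of the rule. The three children have independent labels, so these terms have total expectation $-(T(Pq_{t-1})-T(Pq'_{t-1}))(v)$.

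For each term, put $\chi=1$ if the label of the end reaches the root when the end and all side gates carry distinct labels, and put $\chi=0$ otherwise. When the labels on a frontier are distinct, exactly one of them is passed on. Thus~\eqref{eq:rec} remains true with $\Xi$ replaced by $1$ and each map replaced by the indicator that $w$ is the selected gate. The values $\pm\chi$ over the chains therefore sum to $1$. Including the three additional terms, we obtain
\begin{equation}\label{eq:neutral}
\sum_{\text{terms}}\pm\chi=0.
\end{equation}

Two distinct words \emph{clash} if they have the same site. A word $u\ne\varnothing$ is \emph{linked by depth $r$} if some word of length at most $r$ extending $u$ (possibly $u$ itself) clashes with a word not extending $u$. It is \emph{linked} if this holds for some $r$.

At a stage starting from $u$, the set $F$ consists of sites of words not extending $u$. So if $u\ne\varnothing$ and $I(u,F,w)=1$, then $u$ is linked. Also, a kept strict descendant of $u$ that is not linked is a gate. It follows that
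\begin{equation}\label{eq:linked}
\text{every nonempty proper prefix of an end or of a side gate is linked.}
\end{equation}

Let $\cN$ be the event that some child of the root is linked. Outside $\cN$, the only chains are the three children, and they cancel the three additional terms. By~\eqref{eq:neutral}, the function on the left-hand side of Claim~\ref{cl:exp}, evaluated at $v$, equals
\begin{equation}\label{eq:split}
\E\Big[\one_\cN\sum_{\text{terms}}\pm g\big(\Delta_{t-|w|}(Y_w)-\theta\big)\Big]
+\E\Big[\one_\cN\sum_{\text{terms}}\pm(g\theta-\chi\theta)\Big].
\end{equation}

\paragraph{Step 3: Deep explorations are unlikely.}
The \emph{height} of a clash is the distance from its two words to their last common ancestor. A clash of height $j$ is \emph{long} if $\lambda^j\le1/n$, and \emph{short} otherwise. Let $\cL$ be the event that some clash is long. For any fixed word $w$, one of the two branches of a clash shares no edge with the path to $w$. Exposing that branch last gives
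\begin{equation}\label{eq:long}
\Prob(\cL\mid Y_w)\le C^t/n.
\end{equation}

For $w\ne\varnothing$, let $r(w)$ be the least $r\ge|w|$ such that all nonempty proper prefixes of $w$, and at least one child of the root, are linked by depth $r$. Put $r(w)=\infty$ if there is no such $r$. By~\eqref{eq:linked}, on $\cN$ it is finite for all ends and side gates. Let $\cE_r$ be the event that $r(w)=r$ for some $w$. This event is determined by the positions in the first $r$ levels. We claim that
\begin{equation}\label{eq:deep}
\Prob(\cE_r\setminus\cL)\le(C\lambda^{1/2})^r.
\end{equation}

Fix a word $w$ of length $h\le r$, with prefixes $u_0,\ldots,u_h$. For $a<h$, let $S_a$ be the largest height of a short clash that has last common ancestor $u_a$ and has one word extending $u_{a+1}$. Put $S_a=0$ if there is no such clash. Condition on the path to $w$ and on the subtree of $u_{a+1}$, which determines $S_{a+1},\ldots,S_{h-1}$. Then $S_a=j\ge1$ has probability at most $4(9\lambda)^j$. So $S=\sum_aS_a$ satisfies $\E(45\lambda)^{-S}\le2^h$.

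Suppose that $r(w)=r$ and that $\cL$ fails. One possibility is that $r$ is the first depth by which a child of the root is linked. This has probability at most $4(9\lambda)^r$, and it is the only possibility when $r=1$. Otherwise, either $r=h$, or some $u_a$ with $1\le a<h$ is first linked at depth $r$. If $u_a$ is linked through a clash at depth $r'$, then one of the intervals $(a',a'+S_{a'}]$ with $a'<a$ contains $[a,r']$. In both remaining cases these intervals therefore cover $1,\ldots,r-1$. Hence $S\ge r-1\ge r/2$, which has probability at most $2^r(45\lambda)^{r/2}$. A union bound over $w$ proves~\eqref{eq:deep}.

\paragraph{Step 4: The contribution of the labels.}
Fix a term, and let $\Sigma$ be the set of labels given to its side gates. The rule returns one of its inputs and commutes with permutations of the labels. So, outside $\Sigma$, the map $g$ agrees with a map $g_*$ that is either the identity or a constant in $\Sigma$. Put $\chi'=1$ in the first case and $\chi'=0$ in the second. If the side gates have distinct labels, then $\chi'=\chi$. For every zero-sum vector $y$ we have $g_*y=\chi'y$, and thus
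\begin{equation}\label{eq:g}
gy=\chi'y+\sum_{a\in\Sigma}y(a)\big(e_{g(a)}-e_{g_*(a)}\big).
\end{equation}
In particular, $|gy|\le(1+\sqrt{2|\Sigma|})\,|y|$.

Consider the first expectation in~\eqref{eq:split}. If $r$ is the largest finite value of $r(\cdot)$, then $\cE_r$ holds, $|\Sigma|\le3^r$, and each word is the end of at most $2^r$ terms. The integrand therefore has norm at most
\[
\sum_{r=1}^tC^r\one_{\cE_r}\sum_{1\le|w|\le r}|\Delta_{t-|w|}(Y_w)-\theta|.
\]
Outside $\cL$, we use Cauchy--Schwarz,~\eqref{eq:deep} and the stationarity of $\pi$. The contribution to the norm $\|\cdot\|$ is at most $\sum_{s<t}\zeta^{t-s}\|\Delta_s-\theta\|$. On $\cL$, by~\eqref{eq:long} and~\eqref{eq:crude}, the contribution is at most $C^tn^{-1}(|\theta|+\|P^tb\|)$.

Now consider the second expectation. For $a\in\Sigma$, both $g(a)$ and $g_*(a)$ lie in $\Sigma$. By~\eqref{eq:g}, coordinate $i$ of $g\theta-\chi\theta$ has absolute value at most
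\begin{equation}\label{eq:coord}
|\theta(i)|\one_{\{\text{two side gates share a label}\}}+|\theta(i)|\one_{\{i\in\Sigma\}}+\sum_{a\ne i}|\theta(a)|\one_{\{a,i\in\Sigma\}}.
\end{equation}
Take a union bound over the one or two side gates $z,z'$ responsible for each indicator. Group the resulting summands by $r=\max\{r(w),r(z),r(z')\}$. For a given $r$ the event $\cE_r$ holds, and there are at most $C^r$ choices of the chain and of $z,z'$.

Condition on the positions in the first $r$ levels, and put $Q=\sum_{|u|=r}(q_{t-r}+q'_{t-r})(Y_u)$. The label $\xi(z)$ is the label in $\cH(z)$ of some kept word of length $r$, and likewise for $\xi'(z)$. Hence $a\in\{\xi(z),\xi'(z)\}$ has conditional probability at most $Q(a)$. For distinct $z,z'$ these events are conditionally independent, since they use disjoint subtrees. So each choice contributes to~\eqref{eq:coord}, in conditional expectation, at most
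\[
|\theta(i)|\,|Q|^2+|\theta(i)|\,Q(i)+Q(i)\,|\theta|\,|Q|.
\]
As a vector in $i$, this has norm at most
\[
|\theta|\Big(2|Q|^2+\max_{i\in\Lambda}Q(i)\Big)
\le C^r|\theta|\Big(m_{t-r}+\sum_{|u|=r}\big(|q_{t-r}(Y_u)-\phi_{t-r}|+|q'_{t-r}(Y_u)-\phi'_{t-r}|\big)\Big).
\]
We multiply by $\one_{\cE_r}$ and use~\eqref{eq:deep} and~\eqref{eq:long} as before. The second expectation in~\eqref{eq:split} then has norm at most $\sum_{s<t}\zeta^{t-s}(m_s+d_s)|\theta|+C^t|\theta|/n$. This proves Claim~\ref{cl:exp}.

\paragraph{Step 5: Solving the recursion.}
In this step, $t$ ranges up to its value in Lemma~\ref{lem:key}. Put
\[
a_s=|\delta_s|,\qquad z_0=\|\Delta_0-\delta_0\|\le\|b\|,\qquad z_{s+1}=\big\|\Delta_{s+1}-\big(T(\phi_s)-T(\phi'_s)\big)\big\|.
\]
The left-hand side of the lemma is at most $z_{t+1}$, and $\|\Delta_s-\delta_s\|\le z_s$. Integrating $J$ along segments gives
\begin{gather*}
|\delta_{s+1}-\delta_s|\le3m_sa_s+z_{s+1},\qquad a_{s+1}\ge a_s/20-z_{s+1},\\
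\big\|T(Pq_t)-T(Pq'_t)-\big(T(\phi_t)-T(\phi'_t)\big)\big\|\le C\lambda(z_t+d_ta_t).
\end{gather*}
The second inequality uses $\gamma_s,\gamma'_s\le0.95$. The third uses that $J$ is bounded and Lipschitz on the simplex. Apply Claim~\ref{cl:exp} at time $t+1$ with $\theta=\delta_t$, and use $\|\Delta_s-\delta_t\|\le z_s+\sum_{r=s}^{t-1}|\delta_{r+1}-\delta_r|$. We obtain
\begin{equation}\label{eq:z}
z_{t+1}\le C\sum_{s\le t}\zeta^{t+1-s}\big(z_s+m_sa_s+(m_s+d_s)a_t\big)+\omega_t,
\end{equation}
where $\omega_t=n^{-0.94}(\|b\|_1+\lambda^{t+1}\|b\|)$.

We first bound earlier quantities by later ones. Put $\kappa=\zeta^{1/4}$ and $W_t=\sum_{s\le t}\kappa^{t-s}(z_s+a_s)$. Since $m_s,d_s\le C$, inequality~\eqref{eq:z} gives $z_{t+1}\le C\zeta W_t+\omega_t$. Therefore
\[
W_{t+1}-2a_{t+1}\le\kappa W_t+2z_{t+1}-a_t/20\le2\kappa(W_t-2a_t)+2\omega_t.
\]
With $\tau_t=(2\kappa)^t\|b\|+n^{-0.94}\|b\|_1$, this yields $W_t\le2a_t+C\tau_t$. Hence
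\begin{equation}\label{eq:backa}
a_s+\tau_s\le C\kappa^{s-t}(a_t+\tau_t)\qquad(s\le t).
\end{equation}

We may apply~\eqref{eq:backa} to other pairs of laws. If we compare $\nu$ with the law in which one label $i$ is renamed to an unused label, then $a_s=\sqrt2\,\phi_s(i)$. If all labels are renamed to unused ones, then $a_s=\sqrt{2\gamma_s}$. Doing the same for $\nu'$, and writing $\tau^\circ_t=(2\kappa)^t+n^{-0.94}$, we get
\begin{equation}\label{eq:backm}
m_s+\tau^\circ_s\le C\kappa^{2(s-t)}(m_t+\tau^\circ_t)\qquad(s\le t).
\end{equation}

Next, an induction on $\sum_{s\le t}\zeta^{t-s}z_s$ shows that inequalities of the form $z_{t+1}\le C\sum_{s\le t}\zeta^{t+1-s}z_s+f_t$ imply
\begin{equation}\label{eq:solve}
z_{t+1}\le(C\zeta)^{t+1}z_0+\sum_{s\le t}(C\zeta)^{t-s}f_s.
\end{equation}
For the pair in which all labels of $\nu$ are renamed, we have $\|q_s-\phi_s\|\le z_s$, and the summand in parentheses in~\eqref{eq:z} is at most $C(z_s+\gamma_s+\gamma_t)$. By~\eqref{eq:backm}, we may then take $f_s=C\zeta(m_s+\tau^\circ_s)+Cn^{-0.94}$ in~\eqref{eq:solve}, where $m_s$ refers to the original pair. Using~\eqref{eq:backm} once more, and arguing likewise for $\nu'$, we find that $d_s\le C(m_s+\tau^\circ_s)$.

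Return to the original pair and put $y_t=(m_t+\tau^\circ_t)(a_t+\tau_t)$. By the bounds above, $y_s\le C\kappa^{3(s-t)}y_t$ for $s\le t$, and~\eqref{eq:z} allows us to take $f_s=C\zeta y_s+\omega_s$ in~\eqref{eq:solve}. Since $\zeta=\kappa^4$, this gives
\[
z_{t+1}\le(C\zeta)^{t+1}\|b\|+C\zeta y_t+Cn^{-0.94}\|b\|_1.
\]
Finally, $y_t\le m_ta_t+C\tau_t+3^t\tau^\circ_t\|b\|_1$ by~\eqref{eq:crude}. Lemma~\ref{lem:key} follows once $\lambda$ is small enough in terms of $\eta$.\qed

\section{Amplification and proof of the main theorem}\label{ap:main}

We first estimate the drift and the fluctuations of the forecast. We then treat the unbalanced and the nearly balanced regimes, and finally combine them. Throughout, $2\le k\le n$ and $\unif$ is the uniform law on $[k]$.

\subsection{The drift of the forecast}

\begin{lemma}[Drift]\label{lem:drift}
Let $\nu$ be a product law with labels in $[k]$, and let $s<H$. Suppose that $\gamma_r\le0.95$ for all $r\le s$. Write $p=\phi_s$, $\gamma=\gamma_s$, $D=\phi_{s+1}-\phi_s$, and
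\[
\eps_i=2\eta^{s+1}\sqrt{\phi_0(i)}+2n^{-0.9}\phi_0(i),\qquad
\eps=\sum_i\eps_i\le2\eta^{s+1}\sqrt k+2n^{-0.9}.
\]
Then, for all labels $i$ and $j$,
\begin{align}
|D_i-D_j-(p_i+p_j-\gamma)(p_i-p_j)|&\le\eta(p_i+p_j+2\gamma)|p_i-p_j|+\eps_i+\eps_j,\label{eq:pair}\\
|D_i-(p_i-\gamma)p_i|&\le\eta(p_i+2\gamma)p_i+\eps_i.\label{eq:single}
\end{align}
Moreover, $\mu_{s+1}\ge\mu_s-2\eps$ and $|\phi_{s+1}|\ge|\phi_s|-2\eps$.
\end{lemma}

Note that $\eps\le3n^{-0.9}$ when $s\ge L$.

\begin{proof}
Apply Lemma~\ref{lem:key} with $\nu'$ obtained by exchanging $i$ and $j$, and with $\Lambda=\{i,j\}$. Then $b(v)=2|\nu_v(i)-\nu_v(j)|$ and $m_s=p_i+p_j+2\gamma$, which gives~\eqref{eq:pair}. Taking $j$ to be an unused label gives~\eqref{eq:single}.

Put $G_{ij}=p_jD_i-p_iD_j=p_j(D_i-D_j)-(p_i-p_j)D_j$, so that $D_i=\sum_jG_{ij}$. If $p_i\ge p_j$, the two estimates give
\[
G_{ij}\ge p_j(p_i-p_j)\big(p_i-4\eta(p_i+\gamma)\big)-p_j\eps_i-p_i\eps_j.
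\]
If $p_i=\mu_s$, then $p_i\ge\gamma$, and summing over $j$ gives $D_i\ge-2\eps$.

In the following sums each unordered pair is counted once, with $p_i\ge p_j$. We have $\langle p,D\rangle=\sum(p_i-p_j)G_{ij}$. Let
\[
V=\sum p_ip_j(p_i-p_j)^2=\sum_ip_i(p_i-\gamma)^2.
\]
Separating the pairs according to whether $p_i\ge\gamma/2$, we get
\[
\sum\gamma p_j(p_i-p_j)^2\le2V+\frac{\gamma^2}2\sum_{i:\,p_i<\gamma/2}p_i\le4V.
\]
Hence $\langle p,D\rangle\ge(1-20\eta)V-\sum_i(p_i+\gamma)\eps_i\ge-2|p|\eps$, which implies $|p+D|\ge|p|-2\eps$.
\end{proof}

\subsection{The fluctuations of the forecast}

The vector $\phi_s(\nu)$ is affine in each $\nu_v$. For a zero-sum $\theta\in\mathbb R^k$, let $\partial_{v,\theta}$ denote differentiation with respect to $\nu_v$ in the direction $\theta$. Fix a finite family of pairs $(v,\theta)$ such that $\sum_\theta|\theta|_1^2\le4$ for each $v$. Let $\sD_s$ be the matrix with columns $\sqrt n\,\partial_{v,\theta}\phi_s(\nu)$.

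\begin{lemma}\label{lem:grad}
Let $\nu$ be a product law with labels in $[k]$. Suppose that $\mu_s\le0.9$ for all $s\le L$, and that $\mu_L\le7k^{-1/5}$. Then $\sD_L=\sB(\sD_0+\sE)$, where
\[
\|\sB\|,\ \|\sB^{-1}\|\le Ce^{C\mu_LL},\qquad \|\sE\|_\HS\le\eta^{1/30}.
\]
\end{lemma}

\begin{proof}
We write $\sD_{s+1}=\sB_s\sD_s+\sE_s$ for each $s<L$, treating early and late rounds separately. Let $s_0$ be the least $s\ge0$ with $\eta^{s+1}\le k^{-2}$. Then $s_0\le L$ and $2^{s_0}\le k^{1/30}$. By Lemma~\ref{lem:drift},
\begin{equation}\label{eq:mulate}
\mu_s\le\mu_L+8\eta^{s+1}\sqrt k+n^{-0.8}\qquad(s_0\le s\le L).
\end{equation}
Also,~\eqref{eq:single} gives $\mu_s\le2\mu_{s+1}+4\eta^{s+1}+4n^{-0.9}$. For $s<s_0$ we have $1/k<\eta^{(s+1)/2}$, and hence
\begin{equation}\label{eq:muearly}
\mu_s\le Ck^{-1/6}+8\eta^{s+1}\le C\eta^{(s+1)/12}\qquad(s<s_0).
\end{equation}

\smallskip\noindent
\textbf{Late rounds.}
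For a coefficient vector $y$, perturb each $\nu_v$ in the direction $\sqrt n\sum_\theta y_{v,\theta}\theta$. This perturbation has $\|b\|_1\le\|b\|\le3|y|$. Differentiating Lemma~\ref{lem:key} gives
\[
|(\sD_{s+1}-J(\phi_s)\sD_s)y|\le4\eta\mu_s|\sD_sy|+3(\eta^{s+1}+n^{-0.9})|y|.
\]
This holds first when every $\nu_v$ has full support in $[k]$, and then in general by continuity. So the vector on the left is the image of the pair $(4\eta\mu_s\sD_sy,\ 3(\eta^{s+1}+n^{-0.9})y)$ under a linear map of norm at most $2$. Consequently,
\begin{equation}\label{eq:step}
\sD_{s+1}=\sB_s\sD_s+\sE_s,\qquad\|\sB_s-J(\phi_s)\|\le8\eta\mu_s,\qquad\|\sE_s\|_\HS\le6\sqrt k\,(\eta^{s+1}+n^{-0.9}).
\end{equation}
This derivation only needs $\gamma_r<0.95$ for $r\le s$. We use~\eqref{eq:step} for $s\ge s_0$. There $\|\sB_s^{\pm1}\|\le e^{C\mu_s}$ and $\|\sE_s\|_\HS\le6\eta^{3(s+1)/4}+6n^{-0.4}$.

\smallskip\noindent
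\textbf{Early rounds.}
For $s<s_0$, take $\sB_s=\mathrm{Id}$ and $\sE_s=\sD_{s+1}-\sD_s$. Put $K=\lceil\eta^{-(s+1)/2}\rceil\le k$, and let $h\colon[k]\to[K]$ be a uniformly random map. A superscript $h$ refers to the law $(h\nu_v)$ and the directions $(v,h\theta)$.

We have $\partial_{v,\theta}\phi_r=\E\sum_a\theta(a)e_{g(a)}$, where $g(a)$ is the label of a $\pi$-random vertex at time $r$ when $v$ starts with label $a$. The sum vanishes unless the history of that site contains $(v,0)$, which has probability at most $3^r\pi(v)$. Thus $\|\sD_r\|_\HS$ and $\|\sD^h_r\|_\HS$ are at most $3^{r+1}$.

Applying $h$ commutes with the dynamics in a history unless $h$ merges two of its at most $3^r$ initial labels. This has probability at most $9^r/K$. By Minkowski's inequality,
\begin{equation}\label{eq:hash}
\E_h\|\sD^h_r-h\sD_r\|_\HS^2\le C^{r+1}/K,\qquad\E_h|\phi^h_r-h\phi_r|^2\le C^{r+1}/K.
\end{equation}
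For every vector $y$, we have $\E_h|hy|^2=(1-1/K)|y|^2+(\sum_ay_a)^2/K$. Since $|h\phi_r|\ge|\phi_r|$, it follows that $\E_h(|\phi^h_r|-|\phi_r|)^2\le C^{r+1}/K$.

So, with probability at least $1-C^{s+1}/K$, we have $\gamma^h_r<0.95$ for all $r\le s$. In that case~\eqref{eq:step}, applied with $K$ labels, gives
\[
\|\sD^h_{s+1}-\sD^h_s\|_\HS\le C3^s|\phi^h_s|+6\sqrt K(\eta^{s+1}+n^{-0.9}).
\]
The columns of $\sE_s$ are zero-sum. By~\eqref{eq:hash} and~\eqref{eq:muearly},
\[
\|\sE_s\|^2_\HS\le2\,\E_h\|h\sE_s\|^2_\HS\le C^{s+1}\big(\gamma_s+K^{-1}+K\eta^{2s+2}+Kn^{-1.8}\big)\le C^{s+1}\eta^{(s+1)/12}.
\]

\smallskip\noindent
\textbf{Conclusion.}
Take $\sB=\sB_{L-1}\cdots\sB_0$ and $\sE=\sum_{s<L}(\sB_s\cdots\sB_0)^{-1}\sE_s$. The bound on $\sB^{\pm1}$ follows from~\eqref{eq:mulate}. Since $\|\sB_s^{-1}\|\le C$, we have $\|\sE\|_\HS\le C\eta^{1/24}+o(1)\le\eta^{1/30}$.
\end{proof}

\begin{lemma}[Fluctuations]\label{lem:noise}
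There is an absolute constant $C_*\ge1$ such that the following holds. Let $X_0=x$ have labels in $[k]$, with $\mu_s(x)\le0.85$ for $s\le L+1$ and $\mu_L(x)\le2k^{-1/5}$. Put $Z=\Phi_1-\E\Phi_1$, and let $M\ge C_*\exp(C_*\mu_L(x)L)$. Then
\[
\frac1{M^2n}\le\E|Z|^2\le\frac{M^2}n.
\]
If also $|\phi_1(x)-\unif|_1\le10^{-4}$, then $\E(Z_i-Z_j)^2\ge1/(M^2kn)$ for at least half of the pairs $\{i,j\}\subseteq[k]$.
\end{lemma}

\begin{proof}
Let $\nu=T(Px)$ be the law of $X_1$. It satisfies the hypotheses of Lemma~\ref{lem:grad}, with $\mu_L(\nu)\le3\mu_L(x)$. By Lemma~\ref{lem:conc}, with probability at least $1-n^{-19}$ so does $X_1$, with $\mu_L(X_1)\le3\mu_L(x)+n^{-0.47}$.

\smallskip\noindent
\textbf{Upper bound.}
Let $X'_1$ be an independent copy of $X_1$. Form $\sD_L$ at $X_1$ with the directions $(v,e_{X'_1(v)}-e_{X_1(v)})$. Efron--Stein gives $\E|Z|^2\le\E\|\sD_L\|^2_\HS/n$. We apply Lemma~\ref{lem:grad}, and use $\|\sD_L\|_\HS\le3^{L+1}$ on the exceptional event.

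\smallskip\noindent
\textbf{Lower bounds.}
Now form the matrices at $\nu$, with the directions $(v,\sqrt{\nu_v(a)}\,(e_a-\nu_v))$ for $a\in[k]$. The orthogonality bound of Appendix~\ref{ap:tools} says that $n\operatorname{Cov}Z\succeq\sD_L\sD_L^\top$. With $p=\phi_0(\nu)=\phi_1(x)$,
\[
\sD_0\sD_0^\top=n\sum_v\pi(v)^2(\operatorname{diag}\nu_v-\nu_v\nu_v^\top)
\succeq\frac12\Big(\operatorname{diag}p-pp^\top-\sum_v\pi(v)(\nu_v-p)(\nu_v-p)^\top\Big).
\]
The last sum has trace $\|\nu-p\|^2\le9\lambda^2$. Since $|p|^2\le0.85$, we get $\|\sD_0\|_\HS\ge1/4$. Lemma~\ref{lem:grad} now gives the lower bound on $\E|Z|^2$.

Suppose that $|p-\unif|_1\le10^{-4}$, and let $\Pi$ be the projection onto the zero-sum vectors. Then $(\sD_0+\sE)(\sD_0+\sE)^\top$ dominates $\Pi/(2k)$ minus a symmetric matrix of trace norm at most $10^{-3}$. That matrix has at most $k/250$ eigenvalues above $1/(4k)$. Hence $\sD_L$ has at least $k-1-k/250$ singular values that are at least $\vartheta=1/(2\|\sB^{-1}\|\sqrt k)$. The corresponding left singular vectors span a space $U$ of zero-sum vectors.

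Suppose that $|\sD_L^\top(e_i-e_j)|<\vartheta/2$ for more than half of the pairs. Then some $i$ has $d\ge k/4$ such partners $j$. Let $U'$ be the span of these $d$ vectors $e_j-e_i$. The map $y\mapsto\sum_jy_j(e_j-e_i)$ does not decrease norms, so $\sD_L^\top$ has Hilbert--Schmidt norm less than $\sqrt d\,\vartheta/2$ on $U'$. But $\dim(U\cap U')\ge d-k/250\ge d/2$, so this norm is at least $\sqrt{d/2}\,\vartheta$. This contradiction proves the last assertion.
\end{proof}

\subsection{The unbalanced regime: elimination of labels}

Call a configuration $x$ \emph{decided} if $\mu_s(x)>0.8$ for some $s\le L+1$. When $X_t$ is undecided, Lemma~\ref{lem:drift} with $s=L$ describes $\E[\Phi_{t+1}\mid X_t]-\Phi_t$.

\begin{lemma}\label{lem:decided}
From a decided configuration, consensus is reached within $O(\log n)$ rounds with probability at least $1/4$.
\end{lemma}

\begin{proof}
Suppose that $\phi_s(i)>0.8$, and let $y_t$ be the $\pi$-mass of the vertices not labeled $i$ at time $t$. A vertex fails to adopt $i$ only if two of its samples have other labels. So $\E[y_{t+1}\mid X_t]\le3(y_t^2+\lambda^2y_t)$, which is at most $0.95y_t$ when $y_t<0.3$. Since $\E y_s<0.2$, optional stopping shows that $y_t\ge0.3$ for some $t\ge s$ with probability at most $2/3$. On the complementary event, the expectation of $y_t$ decays geometrically. Finally, $y_t<1/(2n)$ implies $y_t=0$.
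\end{proof}

Set $a_*=C_0\sqrt{(\log n)/n}$.

\begin{lemma}\label{lem:initial}
From any configuration, with probability at least $1/2$, there is a time $t=O(\sqrt{n\log n})$ at which $X_t$ is decided or $|\Phi_t|^2\ge a_*$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the first such time, and suppose that $\sigma>0$. For $t<\sigma$, Lemma~\ref{lem:noise} applies with $k=n$ and $M\le C$. Together with Lemma~\ref{lem:drift}, it gives
\[
\E[|\Phi_{t+1}|^2\mid X_t]\ge|\Phi_t|^2-12\sqrt{a_*}\,n^{-0.9}+1/(M^2n)\ge|\Phi_t|^2+c/n.
\]
By Lemma~\ref{lem:conc}, $|\Phi_{t+1}|\le3|\Phi_t|+n^{-0.48}$ except with probability $n^{-20}$. Hence, for $t\le n$,
\[
(ct/n)\,\Prob(\sigma>t)\le\E|\Phi_{\sigma\wedge t}|^2\le11a_*.
\]
It remains to take $t=\lceil Cna_*\rceil$.
\end{proof}

\begin{lemma}[Elimination]\label{lem:elim}
Let $X_0$ have labels in $[k]$, and suppose that $|\Phi_0|^2\ge a$, where $a_*\le a\le k^{-2/5}$. With probability at least $\beta$, within $O((\log n)/a)$ rounds the process reaches a configuration that is decided or has at most $(1+10\beta)/a$ labels.
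\end{lemma}

\begin{proof}
Put $t_1=\lceil8(\log n)/(\beta a)\rceil$. Let $\sigma$ be the first time at which $X_t$ is decided or $|\Phi_t|^2<(1-\beta)a$.

\smallskip\noindent
\textbf{The norm stays large.}
Let $f(y)$ be the squared distance from $y$ to $\{y':|y'|\ge\sqrt a\}$. For a centered random vector $Z$, we have $\E f(y+Z)\le f(y)+\E|Z|^2$. Let $t<\sigma$. If $|\Phi_t|\ge2\sqrt a$, then Lemmas~\ref{lem:drift} and~\ref{lem:conc} give $f(\Phi_{t+1})=0$ except with probability $n^{-20}$. Otherwise, Lemma~\ref{lem:noise} applies with $M=C_*\exp(2C_*\sqrt aL)$. In both cases,
\[
\E[f(\Phi_{t+1})\mid X_t]\le f(\Phi_t)+C\sqrt a\,n^{-0.9}+M^2/n.
\]
If $a\le L^{-2}$ then $M\le C$, and in any case $M\le n^{0.01}$. Since $a\ge a_*$ and $C_0$ is large, it follows that $\E f(\Phi_{\sigma\wedge t_1})\le\beta^3a/4$. Also, $f(y)\ge\beta^2a/4$ when $|y|^2<(1-\beta)a$. So the probability that $\sigma\le t_1$ and $X_\sigma$ is undecided is at most $\beta$.

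\smallskip\noindent
\textbf{Few labels become large.}
Let $\sigma_i$ be the first time at which $\Phi_t(i)\ge(1-2\beta)a$. For $t<\sigma\wedge\sigma_i$, inequality~\eqref{eq:single} gives
\begin{equation}\label{eq:decay}
\E[\Phi_{t+1}(i)\mid X_t]\le(1-\beta a/2)\Phi_t(i)+\eps_i,
\end{equation}
where $\eps_i$ is computed from $X_t$. By optional stopping, the expected number of labels with $\sigma_i\le\sigma\wedge t_1$ is at most
\[
\frac{1+3t_1n^{-0.9}}{(1-2\beta)a}\le\frac{1+3\beta}a.
\]
By Markov's inequality, this number is at most $(1+10\beta)/a$ with probability at least $6\beta$.

\smallskip\noindent
\textbf{The other labels disappear.}
Put $U_t=\sum_i\E[\Phi_t(i);\,t<\sigma\wedge\sigma_i]$, and $U_t=1$ for $t<0$. For $t\ge L$, the conditional expectation of $\phi_0(X_t)$ given the past up to time $t-L$ is $\Phi_{t-L}$. Summing~\eqref{eq:decay} therefore gives
\[
U_{t+1}\le(1-\beta a/2)U_t+2n^{-0.9}U_{t-L}+n^{-9}.
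\]
Since $2^Ln^{-0.9}=o(a)$, induction yields $U_t\le(1-\beta a/4)^t+n^{-8}$. The expected number of labels $i$ with $t_1<\sigma\wedge\sigma_i$ that are present at time $t_1+L$ is thus at most $2nU_{t_1}=o(1)$.

Combining the three parts, the desired event has probability at least $6\beta-\beta-o(1)$.
\end{proof}

\subsection{The nearly balanced regime: breaking the tie}

\begin{lemma}[Escape from a tie]\label{lem:escape}
Let $k\le\sqrt n$, and let $X_0$ have labels in $[k]$. With probability at least $\beta/2$, there is a time $t=O(k\log n)$ at which $X_t$ is decided or $|\Phi_t|^2>(1+20\beta)/k$.
\end{lemma}

\begin{proof}
Call $X_t$ \emph{balanced} if it is undecided, $|\Phi_t|^2\le(1+20\beta)/k$, and, in the case $k\le L^2$, also $\max_i\Phi_t(i)\le2/k$. Let $\sigma$ be the first time at which $X_t$ is not balanced.

Suppose that only the third condition fails. By~\eqref{eq:single} and Lemma~\ref{lem:conc}, the largest coordinate then grows by a factor of at least $1+1/(2k)$ in the next round, except with probability $n^{-20}$. So a.a.s.\ one of the first two conditions fails within $O(k\log n)$ further rounds. It therefore suffices to show that $\Prob(\sigma\le t_2)\ge\beta$, where $t_2=\lceil A^2k\log n\rceil$. Suppose that this is false.

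\smallskip\noindent
\textbf{The potential.}
Put $M=C_*\exp(3C_*\max\{1,L/k\})$. Lemma~\ref{lem:noise} applies with this $M$ to every balanced configuration. Call a label \emph{regular} at time $t$ if $\Phi_t(i)\ge0.9/k$, and call a pair regular if both its labels are. For $t<\sigma$ we have $|\Phi_t-\unif|^2\le20\beta/k$, so all but a fraction $C\beta$ of the pairs are regular.

For a pair $\{i,j\}$, put $y_t=\sqrt n\,(\Phi_t(i)-\Phi_t(j))/M$. By~\eqref{eq:pair}, for $t<\sigma$ we can write
\begin{equation}\label{eq:y}
y_{t+1}=(1+\rho_t)y_t+\epsilon_t+N_t.
\end{equation}
Here $\rho_t$ and $\epsilon_t$ are determined by $X_t$, and $\E_tN_t=0$, where $\E_t$ is the expectation given the past up to time $t$. We always have $-1.1/k\le\rho_t\le2$, and $\rho_t\ge1/(2k)$ for regular pairs. Also, $|\epsilon_t|\le3n^{-0.4}$. Averaged over pairs, $|\epsilon_t|$ is $o(1/k)$ and $\E_tN_t^2$ is at most $4/k$.

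Let $\psi(y)=\log(A+\sqrt{1+y^2})$, so that $0\le\psi(y_t)\le\log n$. Differentiation shows the following:
\begin{itemize}
\item $|\psi'|\le1$ and $\psi''\ge-A^{-2}$ everywhere, and $\psi''\ge c/A-A^{-2}$ on $[-8,8]$;
\item $y\psi'(y)\in[0,1]$ everywhere, and $y\psi'(y)\ge1/(3A)$ for $|y|\ge1$.
\end{itemize}
We apply these facts to the three terms of~\eqref{eq:y} in turn, and average over pairs. Writing $\Psi_t$ for the average of $\psi(y_t)$, we obtain, for $t<\sigma$,
\begin{equation}\label{eq:pot}
\E_t\Psi_{t+1}-\Psi_t\ge\frac c{Ak}\,\Gamma_t-\frac Ck\big(\beta+A^{-2}\big),
\end{equation}
where $\Gamma_t$ is the average over pairs of
\[
\one_{\{\text{the pair is regular}\}}\Big(\one_{\{|y_t|\ge1\}}+\one_{\{|y_t|<1\}}\,k\,\E_t[N_t^2;\,|N_t|\le4]\Big).
\]
We show below that
\begin{equation}\label{eq:gain}
\E[\Gamma_t;\,t<\sigma]\ge c\qquad(H\le t<t_2).
\end{equation}
Since $A$ is large, $\beta$ is small in terms of $A$, and $H\le\log n$, summing~\eqref{eq:pot} then gives $\log n\ge ct_2/(Ak)\ge cA\log n$. This is the desired contradiction.

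\smallskip\noindent
\textbf{The case $k\ge L$.}
Here $M\le C$. By Lemma~\ref{lem:conc}, $|\phi_1(X_t)-\Phi_{t+1-L}|\le n^{-0.47}$ except with probability $n^{-19}$. If this holds and $t<\sigma$, then $|\phi_1(X_t)-\unif|_1\le\sqrt{20\beta}+o(1)\le10^{-4}$. By Lemma~\ref{lem:noise}, at least a third of the pairs are then regular and satisfy
\[
1/(M^4k)\le\E_tN_t^2\le2.
\]
For such a pair, Lemma~\ref{lem:fourth} with $\ell=1$ gives $\E_tN_t^4\le3(\E_tN_t^2)^2+n^{-0.9}\le7\,\E_tN_t^2$. Hence $\E_t[N_t^2;\,|N_t|\le4]\ge\frac12\E_tN_t^2\ge c/k$, which proves~\eqref{eq:gain}.

\smallskip\noindent
\textbf{The case $k<L$.}
Put $\ell=C_0L$. With probability at least $1-2\beta$, the past up to time $t-\ell$ gives the event $\{\sigma>t\}$ conditional probability at least $1/2$. We condition on such a past and show that the expected fraction of pairs with $|y_t|\ge1$ is at least $1/400$. This implies $\E[\Gamma_t;\,t<\sigma]\ge1/400-C\beta$, as required.

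Shift time so that $t-\ell$ becomes $0$, and write $\phi_s=\phi_s(X_0)$. Let $\mathcal G$ be the event in the second part of Lemma~\ref{lem:conc}. It contains an outcome in which $X_0,\ldots,X_\ell$ are all balanced. So, on all of $\mathcal G$, these configurations satisfy the inequalities defining balance up to $O(n^{-0.47})$. As $k<L$, this error does not affect the estimates above. Likewise, Lemma~\ref{lem:drift} applies to $X_0$ for all $s\le L+\ell$.

All but $C\beta k$ labels satisfy $\phi_{L+\ell}(i)\ge0.9/k$. By~\eqref{eq:single} and $\gamma_s\ge1/k$, a coordinate of $\phi_s$ that is below $0.9/k$ for some $s\ge L$ stays below it up to $s=L+\ell$. So, on $\mathcal G$, these labels satisfy $\Phi_r(i)\ge0.9/k-n^{-0.47}$ for all $r\le\ell$. For a pair of them, $\rho_r\ge1/(2k)$ on $\mathcal G$ for all $r<\ell$. Since $((1+\rho)y+\epsilon)^2\ge(1+\rho)y^2-\epsilon^2/\rho$ for $\rho>0$, equation~\eqref{eq:y} gives
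\[
\E y_{r+1}^2\ge\Big(1+\frac1{2k}\Big)\E y_r^2+\E N_r^2-n^{-0.7}\qquad(r<\ell).
\]

On $\mathcal G$, the last part of Lemma~\ref{lem:noise} applies at every time $r\in[L,2L)$. At each such time, half of the pairs have $\E_rN_r^2\ge1/(M^4k)$. By averaging, a fraction $1/3-o(1)$ of the pairs satisfy $\sum_{r=L}^{2L-1}\E N_r^2\ge L/(4M^4k)$. Hence, for at least a quarter of all pairs,
\[
\E y_\ell^2\ge\frac{\exp((C_0-2)L/(3k))}{4M^4}-o(1)\ge2,
\]
because $M=C_*e^{3C_*L/k}$, $L/k>1$, and $C_0$ is large. For these pairs, Lemma~\ref{lem:fourth} gives $\E y_\ell^4\le25(\E y_\ell^2)^2$. The Paley--Zygmund inequality then yields
\[
\Prob(|y_\ell|\ge1)\ge\Prob\big(y_\ell^2\ge\tfrac12\E y_\ell^2\big)\ge\frac{(\E y_\ell^2)^2}{4\,\E y_\ell^4}\ge\frac1{100}.
\]
This gives the fraction $1/400$ and completes the proof.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
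The number of labels never increases. Put $k_*=(1+10\beta)/a_*\le\sqrt n$.

Suppose that $k$ labels remain, where $2\le k\le k_*$, and rename them $1,\ldots,k$. Apply Lemma~\ref{lem:escape}, and then Lemma~\ref{lem:elim} with $a=(1+20\beta)/k$. If a decided configuration is met, apply Lemma~\ref{lem:decided} instead. With probability bounded away from zero, at most $(1-5\beta)k$ labels remain after $O(k\log n)$ rounds. By the Markov property, the expected time needed for this reduction is $O(k\log n)$. Summing a geometric series, the expected consensus time is $O(k\log n)$.

If more than $k_*$ labels remain, use Lemma~\ref{lem:initial}, then Lemma~\ref{lem:elim} with $k=n$ and $a=a_*$, and Lemma~\ref{lem:decided} if needed. In the same way, the number of labels drops to at most $k_*$ in expected time $O(\sqrt{n\log n})$. Since $k_*\log n=\Theta(\sqrt{n\log n})$, this proves the theorem for large $n$.

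For the remaining values of $n$, the graph is connected and not bipartite, so consensus can be reached from every configuration. The finitely many expected consensus times are therefore finite, and we increase $K_0$ to cover them.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
By symmetry and Lemma~\ref{lem:conc}, a.a.s.\ we have
\[
|\phi_s(X_0)-\unif|\le n^{-0.48}\qquad\text{and}\qquad|\phi_s(X_{t+1})-\phi_{s+1}(X_t)|\le n^{-0.48}
\]
for all $s\le L$ and $t\le n$. We work on this event. Put $g_t=\max_{i,j\in[k]}|\Phi_t(i)-\Phi_t(j)|$, and suppose that $g_r\le1/(10k)$ for all $r\le t$.

Each $\phi_s(X_t)$ with $s\le L$ is within $n^{-0.47}$ of $\unif$ or of some $\Phi_r$ with $r\le t$. So Lemma~\ref{lem:drift} applies to $X_t$, and~\eqref{eq:pair} gives $g_{t+1}\le(1+2/k)g_t+3n^{-0.48}$. By induction,
\[
g_t\le4kn^{-0.48}e^{2t/k}\le\frac1{10k}\qquad\text{for all }t\le\frac{k\log n}{30},
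\]
where we used $k\le n^{1/5}$. At consensus $g_t=1$, so consensus has not been reached by this time.
\end{proof}

\end{document}
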